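# Hidden Factors and List Decoding of Reed–Solomon Codes in Every Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reed–Solomon codes with random evaluation points achieve list decoding capacity over fields of linear size, but the proofs of this fact give no decoder. Brakensiek, Chen, Putterman, Zhang, and Zheng recently gave a decoder for prime fields, with running time $n^{O_\epsilon(1)}$. Its guarantee is false for some Reed–Solomon codes in small characteristic. In that setting, capacity has been reached algorithmically only by changing the code, as in folding, or by special evaluation points in fields of size $n^{O_\epsilon(1)}$.

We show that over *every* finite field of size at least $C_\epsilon n$, almost every Reed–Solomon code of length $n$ and rate $R$ can be list decoded, and list recovered, from a $1-R-\epsilon$ fraction of errors in quasi-linear time. Over fields of linear size, including those of characteristic two, we also construct such codes in deterministic polynomial time, with a deterministic decoder and list size $O(1/\epsilon)$ for list decoding. As a consequence, Reed–Muller codes on the corresponding grids are list decodable up to distance, without folding.

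## 1 Introduction and overview

For a set $A\subseteq\mathbb F_q$ of size $n$, the **Reed–Solomon (RS) code** $\mathrm{RS}(A;k)$ consists of the evaluations on $A$ of all polynomials of degree less than $k$. Its rate is $R=k/n$. The **Reed–Muller (RM) code** $\mathrm{RM}_m(A;k)$ is defined in the same way, with $m$-variate polynomials of total degree less than $k$ and the grid $A^m$. Both have relative distance $1-(k-1)/n$.

### 1.1 The list decoding problem

A code is **$(\rho,L)$-list decodable** if every Hamming ball of relative radius $\rho$ contains at most $L$ codewords. A list decoder must find these codewords. Every RS code can be list decoded efficiently up to the Johnson radius $1-\sqrt R$ [GS99]. The information theoretic limit, or *capacity*, is $1-R$.

#### Random evaluation points

For random $A$, the code $\mathrm{RS}(A;k)$ is $(1-R-\epsilon,O(1/\epsilon))$-list decodable [BGM23, GZ23], even when $q=O_\epsilon(n)$ [AGL24]. These results hold in every characteristic, but they are purely combinatorial.

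#### Prime fields

Brakensiek, Chen, Putterman, Zhang, and Zheng [BCP+26] showed that RS codes over prime fields can be list decoded up to capacity for every evaluation set; see also [Jer26, HKS26]. The exponent of the running time depends on $\epsilon$. This is unavoidable for arbitrary evaluation sets, since the list size can be an arbitrarily large power of $n$ [AGG26b].

#### The role of the characteristic

Decoders based on derivatives need large characteristic. The usual remedy is to change the code. Folded RS codes [GR08, GW13] replace univariate multiplicity codes, and the folded RM codes of Venkitesh [Ven24] replace the multivariate multiplicity codes decoded in [BHKS24].

For plain RS codes, the obstruction is real: full-length codes in small characteristic can have superpolynomial lists just beyond the Johnson radius [AGG26b, Zhu26]. On the positive side, Alrabiah, Goyal, and Guruswami [AGG26a] construct special evaluation sets in extension fields of size $n^{O_\epsilon(1)}$ that achieve capacity, with optimal list size and deterministic decoding. Another deterministic construction beyond the Johnson radius appears in [CGG+26].

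To our knowledge, two problems recorded in [Ven24] remained open for linear-size fields of small characteristic. One is to decode random RS codes up to capacity. The other is to construct equally good codes explicitly. We solve both.

### 1.2 Hidden derivatives and divided differences

Following [BCP+26], we regard the first Hasse derivatives of the message $f$ as unknowns:
$$Y(T)=Y_0+Y_1T+\dots+Y_dT^d\equiv f(X+T)\pmod{T^{d+1}}.$$
The message is then a point of affine $(d+1)$-space over $\mathbb F_q(X)$. If $f(\alpha)=w(\alpha)$, then the first $d+1$ coefficients in $T$ of the divided difference
$$\frac{Y(T)-w(\alpha)}{X+T-\alpha}$$
have no pole at $X=\alpha$. This information suffices to interpolate one equation $Q(X,Y)=0$ that holds for all close messages.

The decoder of [BCP+26] then solves this differential equation. In small characteristic, such an equation can have exponentially many solutions. Our decoder instead interpolates again on each component of the solution set, and repeats until $Y_0$ is determined. The main task is to prove that a new equation always exists.

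### 1.3 Our results

Below, $\widetilde O$ hides factors polynomial in $\log q$, and constants depending on $\epsilon,\ell,m$. The decoders are Las Vegas algorithms. They are deterministic whenever the characteristic is $O(n)$.

**Theorem 1.1.** *For every $\epsilon>0$ and $\ell,L\ge1$, there is a constant $C_0$ with the following property. Let $n\ge C_0$, and let $q\ge C_0n$ be any prime power. With probability at least $1-2^{-n}$, a uniformly random $n$-subset $A\subseteq\mathbb F_q$ satisfies the following for all $k\le n$.*

*(a) Given words $w_1,\dots,w_\ell:A\to\mathbb F_q$, one can find in time $\widetilde O(n)$ all $f$ of degree less than $k$ such that $f(\alpha)\in\{w_1(\alpha),\dots,w_\ell(\alpha)\}$ for at least $k+\epsilon n$ points $\alpha\in A$. There are $O_{\epsilon,\ell}(1)$ such $f$.*

*(b) The code $\mathrm{RS}(A;k)$ is $\big(\frac{L}{L+1}(1-R-\epsilon),L\big)$-list decodable.*

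*A set $A$ with these properties can be constructed deterministically in time $q^{O_{\epsilon,\ell,L}(1)}$.*

The case $\ell=1$ of (a) is list decoding up to capacity. Part (b) matches the generalized Singleton bound up to $\epsilon$. Applied with $\epsilon/2$, it gives list size at most $2/\epsilon$ at radius $1-R-\epsilon$. For random $A$, part (b) is the theorem of [AGL24]. Its new content is that it also holds for the constructed sets.

**Theorem 1.2.** *Fix also $m\ge1$, and allow the constants in Theorem 1.1 to depend on $m$. Then the same sets $A$ have the property that, for all $k\le n$, the code $\mathrm{RM}_m(A;k)$ can be list decoded up to radius $1-k/n-\epsilon$ in time $\widetilde O(n^m)$, with constant list size.*

Thus, on these grids, the decoding radius obtained in [Ven24] is attained without folding.

We now outline why a new equation exists on a variety where $Y_0$ is not constant.

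First, we take many independent copies of the variety and pass to differences between the copies. This removes the received word. An agreement pattern now says only that certain differences vanish at $\alpha$. A suitable interpolating function on the product yields one on a single copy (Section 5).

Second, we impose the conditions of *all* patterns at *every* point of $A$. All points then carry the same condition. For generic $A$, a dimension count over $\mathbb F_q$ produces a function that is nonzero on the product (Section 3).

Third, we need one function space in which the conditions of all patterns are cheap, although we know nothing about the variety. This is the main step (Section 4). For each pattern we introduce a formal power series $G(T)$, which we call a *hidden factor*. It acts as a common divisor of the differences that vanish in that pattern. The pattern is then described by the single equation $G(\alpha-X)=0$, whose cost is a difference of two values of a Hilbert function. An averaging argument makes all these costs small at once. We remove the hidden factors at the end by taking a leading coefficient.

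#### Further questions

Our constants are iterated exponentials in $1/\epsilon$ or worse, so the algorithms are not practical. Can they be made polynomial in $1/\epsilon$? Our deterministic construction is a greedy search, and a closed formula for a good set in a linear-size field would also be of interest.

## 2 Preliminaries

**Notation.** Let $p$ be the characteristic of $\mathbb F_q$. Put $\mathbb K=\mathbb F_q(X)$ and $Z_A(X)=\prod_{\alpha\in A}(X-\alpha)$. The degree of a rational function is the degree of its numerator minus that of its denominator. Let $\mathcal O_\infty$ be the ring of rational functions of degree at most $0$. The **index** of the coefficient of $T^i$ in a power series is $i$.

### 2.1 Lattices and reduced bases

Let $V$ be a finite-dimensional $\mathbb K$-space. A **lattice** is a finitely generated $\mathbb F_q[X]$-submodule that spans $V$. Fix a finitely generated $\mathcal O_\infty$-submodule $\Gamma_\infty$ that spans $V$, and put
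$$\deg v=\min\{D:v\in X^D\Gamma_\infty\}.$$
For $V=\mathbb K^r$ we take $\Gamma_\infty=\mathcal O_\infty^r$, which gives the usual degree.

We use the following classical facts, which hold over any coefficient field.

- Every lattice $\Gamma$ has a **reduced basis** $v_1,\dots,v_r$, of degrees $d_1\le\dots\le d_r$. This means that the vectors $X^{-d_i}v_i$ form a basis of $\Gamma_\infty$. Hence $\deg\sum_i g_iv_i=\max_i(\deg g_i+d_i)$.
- If $\Gamma'\subseteq\Gamma$ is a lattice with degrees $d'_i$, then $d_i'\ge d_i$ and $\sum_i(d_i'-d_i)=\dim_{\mathbb F_q}\Gamma/\Gamma'$.
- For $O(1)$ generators in dimension $O(1)$, with numerators and denominators of degree $O(n)$, intersections and reduced bases can be computed deterministically in time $\widetilde O(n)$. This uses fast extended gcds [GG13] and row reduction [GSSV12].

### 2.2 Two facts about monomials

The **weight** of a monomial in the coefficients of power series is the sum of the indices of its factors. The first fact is a form of Levi's lemma [Lev42]. We give a proof that works in all characteristics.

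**Lemma 2.1.** *Let $G(T),H_1(T),H_2(T),\dots$ be power series with indeterminate coefficients. Consider a monomial of degree $a$ in the coefficients of $G$, of degree $b$ in the coefficients of the $H_i$, and of weight $W<ab$. It lies in the ideal generated by the coefficients of the products $G(T)H_i(T)$.*

*Proof.* The ideal is homogeneous for the weight. Let $\psi$ be a linear functional that vanishes on the ideal and on all monomials of weight other than $W$. Apply it coefficientwise to
$$G(x_1)\cdots G(x_a)\,H_{i_1}(x'_1)\cdots H_{i_b}(x'_b).$$
The result is a homogeneous polynomial of degree $W$ that vanishes whenever $x_i=x'_j$. It is therefore divisible by $\prod_{i,j}(x_i-x'_j)$, so it is zero. Thus every such $\psi$ vanishes on the monomial. ∎

**Lemma 2.2** (Efron [Efr65]). *Let $\xi_0,\xi_1,\dots$ be independent geometric random variables on $\mathbb N$ whose sum $\xi$ has finite mean. Let $\mathcal D$ be a downward closed set of finitely supported sequences. Then $\Pr[(\xi_i)_i\in\mathcal D\mid\xi=g]$ is nonincreasing in $g$.*

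Efron's theorem gives this for finitely many independent log-concave variables. The countable case follows by taking a limit.

### 2.3 Decomposing varieties of bounded size

An ideal of $\mathbb K[Y]$ is **absolutely prime** if it generates a prime ideal over the algebraic closure $\overline{\mathbb K}$. All tensor powers over $\mathbb K$ of its quotient ring are then domains.

**Lemma 2.3.** *Suppose we are given $O(1)$ polynomials of degree $O(1)$ in $O(1)$ variables, with coefficients in $\mathbb F_q[X]$ of degree $O(n)$. Suppose $q/n$ exceeds a sufficiently large constant. In time $\widetilde O(n)$, we can compute $O(1)$ absolutely prime ideals that contain these polynomials, and whose zero sets cover all their common zeros over $\mathbb K$. The output generators obey bounds of the same form.*

*Proof.* Let $\mathcal Z$ be the zero set over $\overline{\mathbb K}$. Let $\mathcal Z'$ be the set of points that lie on at least two irreducible components of $\mathcal Z$. We consider the vanishing ideals of $\mathcal Z'$ and of the components.

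The field-independent bounds of [DS84] show that there are $O(1)$ such ideals, all generated in some degree $D=O(1)$. They also show that primality is a first-order property of generators of bounded degree. Represent each ideal by the reduced echelon basis of its part of degree at most $D$. Being one of these finitely many matrices is then a first-order condition, with the input coefficients as parameters.

Apply quantifier elimination for algebraically closed fields. The condition can then be tested with $O(1)$ ring operations. Moreover, each matrix entry is a root of one of $O(1)$ nonzero univariate polynomials of degree $O(1)$, whose coefficients take $O(1)$ ring operations to compute.

If one of the ideals is invariant under $\mathrm{Aut}(\overline{\mathbb K}/\mathbb K)$, its entries lie in $\mathbb F_q(X^{1/p^e})$ for some $p^e=O(1)$. We find all roots in this rational function field by the standard method [GG13]: reduce to separable polynomials, specialize the variable, find roots over $\mathbb F_q$, and apply Newton iteration. This takes time $\widetilde O(n)$. Randomness is used only in $O(1)$ root computations over $\mathbb F_q$, which can instead be done deterministically in time $\widetilde O(p)$. Testing all combinations of roots finds every invariant ideal.

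The ideal of $\mathcal Z'$ is invariant. A $\mathbb K$-point of $\mathcal Z\setminus\mathcal Z'$ lies on a unique component, so that component is invariant too. We output the components whose matrices have entries in $\mathbb K$.

For every other ideal found, expand its generators in the basis $(X^{i/p^e})_{i<p^e}$. The resulting polynomials over $\mathbb K$ vanish at all its $\mathbb K$-points. They define a subset of $\mathcal Z'$, or a subset of a component. In the second case the subset is proper, since otherwise the ideal would be generated over $\mathbb K$. So the dimension drops, and we recurse. ∎

## 3 Generic evaluation sets

We now isolate the only property of $A$ that we need.

A **local condition of size $C$** is a submodule $\Lambda\subseteq\mathbb F_q[t]^r$, with $1\le r\le C$, that contains $t^C\mathbb F_q[t]^r$. Write $\operatorname{codim}\Lambda$ for its codimension over $\mathbb F_q$, and define the lattice
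$$\Lambda(A)=\{Q\in\mathbb F_q[X]^r:\ Q(\alpha+t)\in\Lambda\text{ for all }\alpha\in A\}.$$
We call an $n$-set $A$ **$C$-generic** if the following holds for every such $\Lambda$: the $\mathbb K$-span of the vectors of $\Lambda(A)$ of degree at most $(1+\frac1r\operatorname{codim}\Lambda)\,n$ contains a nonzero vector of $\mathbb F_q^r$.

Vectors of this degree exist for every $A$. The requirement is that their span contain a *constant* vector.

**Proposition 3.1.** *For every $C$ there is $C_0$ such that the following holds for $n\ge C_0$ and $q\ge C_0n$. A random $n$-subset of $\mathbb F_q$ is $C$-generic with probability at least $1-2^{-n}$, and a $C$-generic set can be found deterministically in time $q^{O_C(1)}$.*

*Proof.* Fix $\Lambda$. For a subspace $U\subseteq\overline{\mathbb F}_q(X)^r$, let $U^\circ$ be its module of polynomial vectors. For $\alpha\in\overline{\mathbb F}_q$, let $\operatorname{cost}_\alpha(U)$ be the rank on $U^\circ$ of the map $Q\mapsto Q(\alpha+t)\bmod\Lambda$, with scalars extended to $\overline{\mathbb F}_q$. Put $\operatorname{cost}(U)=\max_\alpha\operatorname{cost}_\alpha(U)$.

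If $U$ is spanned by polynomial vectors of degree at most $h$, then $U^\circ$ has a basis of degree at most $h$. So $\operatorname{cost}_\alpha(U)$ is the rank of a matrix with at most $C^2$ rows, whose entries are polynomials in $\alpha$ of degree at most $h$. Hence
$$\operatorname{cost}_\alpha(U)=\operatorname{cost}(U)\quad\text{for all but at most }C^2h\text{ values of }\alpha.\tag{1}$$

*Reduction to semistable conditions.* For all but finitely many $\alpha$, the modules $(U+U')^\circ$ and $U^\circ+U'^\circ$ have the same image. Therefore cost is submodular. Let $\lambda\le\frac1r\operatorname{codim}\Lambda$ be the minimum of $\operatorname{cost}(U)/\dim U$ over $U\neq0$.

As in the construction of the Harder–Narasimhan filtration, submodularity shows that the minimizers are closed under sums. So there is a unique largest minimizer $U_0$. Cost is invariant under all translations of $X$ and under the Galois group of $\overline{\mathbb F}_q/\mathbb F_q$. The same is then true of $U_0$, so its reduced echelon basis has entries in $\mathbb F_q$.

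Restrict $\Lambda$ to this constant subspace. The restriction is **semistable**, meaning that, with its new rank $r$,
$$\operatorname{codim}\Lambda=\lambda r,\qquad \operatorname{cost}(U)\ge\lambda\dim U\quad\text{for all }U.$$
It now suffices to ensure that $\Lambda(A)$ has a basis of degree at most $(\lambda+1)n$ for every semistable $\Lambda$.

*Adding one point.* As in [GZ23, AGL24], we choose the points one at a time. Let $A$ be the current set. Take a reduced basis of $\Lambda(A)$, with degrees $d_1\le\dots\le d_r\le Cn$, and let $U_i$ be the span of its first $i$ vectors. Call $\alpha\notin A$ **bad** for $\Lambda$ if $\operatorname{cost}_\alpha(U_i)<\operatorname{cost}(U_i)$ for some $i$. By (1), at most $C^4n$ points are bad.

Suppose $\Lambda$ is semistable, and let $d_i'$ be the degrees after adding $\alpha$. The new lattice contains $(X-\alpha)^C\Lambda(A)$, so $d_i\le d_i'\le d_i+C$. Put
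$$x_i=d_i-\lambda|A|,\qquad\delta_i=d_i'-d_i-\lambda,\qquad S_i=\delta_1+\dots+\delta_i.$$
Then $|\delta_i|\le C$, and $S_r=0$ by the Chinese remainder theorem.

If $d_{i+1}-d_i>C$, then the first $i$ new basis vectors have degree less than $d_{i+1}$. So they span $U_i$. Since $\Lambda(A)\cap U_i$ agrees with $U_i^\circ$ locally at $\alpha$, we get $S_i=\operatorname{cost}_\alpha(U_i)-\lambda i$. This is nonnegative when $\alpha$ is not bad. For such $\alpha$,
$$\langle x,\delta\rangle=-\sum_{i<r}(d_{i+1}-d_i)S_i\le C^4.$$
Thus a point that is not bad increases $\|x\|^2$ by at most $3C^4$, and any point increases $\|x\|$ by at most $C^2$. After $n$ points, of which $b_\Lambda$ were bad, we have
$$\|x\|\le C^2(\sqrt{3n}+b_\Lambda).$$
For large $n$, this is at most $n$ provided $b_\Lambda\le n/(2C^2)$.

*Choosing the points.* There are at most $q^{2C^4}$ local conditions. Put $\beta=C^4n/(q-n)$, and consider the potential $\sum_\Lambda\beta^{-b_\Lambda}$. A random new point at most doubles it in expectation. So the probability that some $b_\Lambda$ exceeds $n/(2C^2)$ is at most
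$$q^{2C^4}\,2^n\,\beta^{n/(2C^2)}\le2^{-n},$$
once $n$ and $q/n$ are large enough. For the deterministic construction, choose at each step the point that minimizes the potential. ∎

## 4 Interpolation with hidden factors

We describe an agreement pattern by a space of linear forms on $\mathbb F_q^r$, namely the forms that vanish in that pattern.

Let $\kappa\ge0$ be an integer. A sequence $E_1,\dots,E_\nu$ of such spaces is **$\kappa$-spanning** if, over some extension $\mathbb F'$ of $\mathbb F_q$, there are distinct points $\beta_1,\dots,\beta_\nu$ and a basis $\varphi_1,\dots,\varphi_r$ of the linear forms over $\mathbb F'(x)$ such that:

- all coefficients of the $\varphi_j$ have degree at most $-\kappa$;
- the only possible finite poles of $\varphi_j$ are simple poles at the $\beta_i$, with residues in $E_i\otimes\mathbb F'$.

These conditions force $\kappa\le\nu$.

**Proposition 4.1.** *For all $r,M\ge1$ and $\eta\in(0,1)$, there are integers $B,d,C$ with the following property. Let $A$ be $C$-generic, and let $E_1,\dots,E_M$ be spaces of linear forms on $\mathbb F_q^r$. Let $\Omega\supseteq\mathbb K$ be a field, and let $F=(F_1,\dots,F_r)\in\Omega[[T]]^r$ satisfy $F(0)\ne0$.*

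*Let $\mathcal M$ be the $\mathbb F_q$-span of all products of $B$ coefficients, of index at most $d$, of the series $F_i(T)$. For $c\in[M]$ and $\alpha\in A$, let $\mathcal M_{c,\alpha}$ be the $\mathbb F_q[X]$-span of all products of $B$ coefficients, of index at most $d$, of the series*
$$F_i(T)\quad(i\in[r])\qquad\text{and}\qquad\frac{\varphi(F(T))}{X+T-\alpha}\quad(\varphi\in E_c).$$
*Then there are a nonzero $\omega\in\Omega$ and integers $g_1,\dots,g_M$ such that:*

*(a) $\omega\in\sum_{0\le i\le\eta Bn}X^i\mathcal M$;*

*(b) $\omega\in(X-\alpha)^{g_c}\mathcal M_{c,\alpha}$ for all $c\in[M]$ and $\alpha\in A$;*

*(c) $g_{c_1}+\dots+g_{c_\nu}\ge(\kappa-\eta\nu)B$ whenever $E_{c_1},\dots,E_{c_\nu}$ is $\kappa$-spanning.*

*Proof.* Put $N=(M+1)(r+1)$. Choose an integer $\gamma$ with
$$\gamma+4M+6M\sqrt N\le\eta\gamma^2,\qquad48Me^{-\gamma}\le\eta.$$
Let $u$ be an integer that is sufficiently large in terms of $\gamma$ and $N$. Set
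$$B=\gamma^2u,\quad\mu=2B-\gamma u,\quad d=99Nu^2+4B,\quad z=e^{-1/u},\quad\theta=1-e^{-2\gamma^2}.$$

**Step 1: The function spaces.** Fix a basis $(\varphi_{c,i})_i$ of each $E_c$. Introduce power series $y_i(T)$, $G_c(T)=\sum_jG_{c,j}T^j$, and $H_{c,i}(T)$, all with indeterminate coefficients. There are at most $N$ series.

Let $\Omega[G^\pm]$ be the polynomial ring over $\Omega$ in the $G_{c,j}$, with the $G_{c,0}$ inverted. We map the indeterminates into this ring by fixing the $G_{c,j}$ and setting
$$y_i(T)\mapsto F_i(T),\qquad H_{c,i}(T)\mapsto\varphi_{c,i}(F(T))/G_c(T).$$

From now on, a *monomial* has total degree exactly $B$ in the coefficients of the $y$- and $H$-series. Write $\deg_{G_c}$ for its degree in the coefficients of $G_c$, and $\deg_{H_c}$ for its degree in the coefficients of all $H_{c,i}$. Its **charge** is the vector $\mathbf j\in\mathbb Z^M$ given by
$$j_c=\deg_{G_c}-\deg_{H_c}.$$
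The image of the monomial is homogeneous of degree $j_c$ in the coefficients of $G_c$.

Let $U(\mathbf j,W)$ be the $\mathbb F_q$-span of the images of the finitely many monomials of charge $\mathbf j$ and weight at most $W$. Put $\overline U(\mathbf j,W)=U(\mathbf j,W)/U(\mathbf j,W-1)$, and define
$$h(\mathbf j,W)=\dim U(\mathbf j,W),\qquad S(\mathbf j)=\sum_{W\ge0}z^W\dim\overline U(\mathbf j,W)=(1-z)\sum_{W\ge0}z^Wh(\mathbf j,W).$$
Multiplication by $G_{c,0}$ shows that $h(\mathbf j-\mathbf e_c,W)\le h(\mathbf j,W)$, where $\mathbf e_c$ is the $c$-th unit vector. Since $F(0)\ne0$, we have $h(\mathbf j,W)\ge1$ for all $\mathbf j\in\mathbb N^M$ and $W\ge0$.

For each $c$, order the monomials of a given charge by increasing weight, then by *decreasing* $\deg_{H_c}$, and then lexicographically. Call a monomial **$c$-standard** if its image is not an $\mathbb F_q$-linear combination of the images of earlier ones. We use two properties.

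- The $c$-standard monomials are closed under division by the variables $G_{c,j}$. Indeed, multiplication by these variables preserves the order and preserves linear relations.
- Let $\overline U_c^{\,g}\subseteq\overline U(\mathbf j,W)$ be the span of the monomials of weight $W$ with $\deg_{H_c}\ge g$. The $c$-standard ones among them form a basis of $\overline U_c^{\,g}$.

**Step 2: Choosing the charge.** Choose $(\mathbf j,W)\in\mathbb N^M\times\mathbb N$ at random, with probability proportional to $\theta^{|\mathbf j|}z^W\dim\overline U(\mathbf j,W)$. For each $c$, this is the charge and weight of a random $c$-standard monomial of nonnegative charge, chosen with probability proportional to $\theta^{|\mathbf j|}z^W$. Expectations involving $\deg_{G_c}$ or $\deg_{H_c}$ refer to this monomial. We prove three estimates.

First, summing over all monomials of nonnegative charge gives
$$\sum\theta^{|\mathbf j|}z^{W/2}\le(B+1)^N(1-\theta)^{-M}\prod_{i\ge1}\big(1-e^{-i/(2u)}\big)^{-N}\le e^{4Nu}.$$
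The three factors account for the $y$- and $H$-variables of index zero, the variables $G_{c,0}$, and the variables of positive index. The last inequality uses $\prod_i(1-e^{-i/(2u)})^{-1}\le e^{\pi^2u/3}$. The normalizing constant of our distribution is at least $1$. Jensen's inequality, applied to $z^{-W/2}$, therefore gives
$$\mathbb E\,W\le8Nu^2.\tag{2}$$

Second, let $\xi_i$, for $i\ge0$, be independent geometric variables with ratios $\theta z^i$, and let $\xi$ be their sum. Then $\mathbb E\,\xi=\sum_i\theta z^i/(1-\theta z^i)$. The corresponding integral equals $u\ln\frac1{1-\theta}=2B$, so
$$2B\le\mathbb E\,\xi\le2B+e^{2\gamma^2},\qquad\operatorname{Var}\xi\le e^{2\gamma^2}\,\mathbb E\,\xi.$$
For large $u$, it follows that $\mathbb E|\xi-2B|\le u/2$ and $\Pr[\xi\ge B]\ge1/2$.

In the random $c$-standard monomial, condition on the exponents of all variables other than the $G_{c,i}$. This fixes $a=\deg_{H_c}\le B$. The remaining exponents are distributed as $(\xi_i)_i$, conditioned on a downward closed event and on $\xi\ge a$. By Lemma 2.2, the first condition reweights the law of $\xi$ by a nonincreasing function. So it cannot increase the conditional mean of $(\xi-2B)_+$. Hence
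$$\mathbb E\,(\deg_{G_c}-2B)_+\le\frac{\mathbb E\,(\xi-2B)_+}{\Pr[\xi\ge B]}\le u.\tag{3}$$

Third, define $\rho(\mathbf j)=\sum_c\big(1-S(\mathbf j-\mathbf e_c)/S(\mathbf j)\big)\ge0$. Shifting the summation index shows that $\mathbb E[S(\mathbf j-\mathbf e_c)/S(\mathbf j)]\ge\theta$. Hence
$$\mathbb E\,\rho(\mathbf j)\le Me^{-2\gamma^2}.\tag{4}$$

By (2), (3), (4) and Markov's inequality, we can fix $\mathbf j\in\mathbb N^M$ such that
$$\mathbb E[W\mid\mathbf j]\le32Nu^2,\qquad\sum_c\mathbb E[(\deg_{G_c}-2B)_+\mid\mathbf j]\le4Mu,\qquad\rho(\mathbf j)\le4Me^{-2\gamma^2}.\tag{5}$$
Define $g_c=\mu-j_c$ and $a_c=\mathbb E[\deg_{H_c}\mid\mathbf j]$. Since $\deg_{G_c}=j_c+\deg_{H_c}$, we obtain
$$j_c+a_c\le2B+4Mu,\qquad\text{and so}\qquad g_c\ge a_c-(\gamma+4M)u.\tag{6}$$

**Step 3: Proof of (c).** Fix $W$, and write $\overline U=\overline U(\mathbf j,W)$. Suppose a monomial of charge $\mathbf j$ and weight $W$ has $\deg_{H_c}>\sqrt W$. Since $j_c\ge0$, it also has $\deg_{G_c}>\sqrt W$. The series $G_cH_{c,i}$ and $\varphi_{c,i}(y)$ have the same image. So Lemma 2.1 rewrites the image of this monomial using monomials of the same charge and weight with one more $y$-factor.

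Repeating this, we see that $\overline U$ is spanned by monomials with at least
$$B_W=\max\{0,\ B-M\lfloor\sqrt W\rfloor\}$$
$y$-factors.

We now compare the degree of a determinant with its poles. This follows the vector bundle approach to filtered spaces of Faltings and Wüstholz [FW94]. Let $\beta_i$ and $\varphi_j$ witness that $E_{c_1},\dots,E_{c_\nu}$ is $\kappa$-spanning. Since the $\varphi_j$ form a basis, $\overline U\otimes\mathbb F'(x)$ is spanned by elements of the following form: a product of $B_W$ coefficients of the series $\varphi_j(y(T))$, times further variables.

Choose a basis among these elements, and let $\Delta(x)\ne0$ be its determinant with respect to a basis of $\overline U$. Then $\deg\Delta\le-\kappa B_W\dim\overline U$, and all finite poles of $\Delta$ are among the $\beta_i$.

Near $\beta_i$, split each $\varphi_j$ into its polar part and its regular part. A term with $g$ polar parts contains $g$ coefficients of series $\varphi(y(T))$ with $\varphi\in E_{c_i}\otimes\mathbb F'$. Rewriting these by means of $G_{c_i}$ and $H_{c_i}$ shows that the term is $(x-\beta_i)^{-g}$ times a combination of elements of $\overline U^{\,g}_{c_i}$, with coefficients regular at $\beta_i$.

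In a basis adapted to this filtration, we see that the pole of $\Delta$ at $\beta_i$ has order at most $\sum_{g\ge1}\dim\overline U^{\,g}_{c_i}$. Therefore
$$\sum_{i=1}^\nu\sum_{g\ge1}\dim\overline U^{\,g}_{c_i}\ \ge\ -\deg\Delta\ \ge\ \kappa B_W\dim\overline U.$$
The inner sum equals the sum of $\deg_{H_{c_i}}$ over the $c_i$-standard monomials of charge $\mathbf j$ and weight $W$. Multiply by $z^W/S(\mathbf j)$, sum over $W$, and use (5). This gives
$$a_{c_1}+\dots+a_{c_\nu}\ge\kappa\big(B-6M\sqrt N\,u\big).$$
Now (c) follows from (6), the bound $\kappa\le\nu$, and the choice of $\gamma$.

**Step 4: A cheap local condition.** Let $t$ be an indeterminate, and put
$$\widetilde G_c(t)=\sum_{i<\mu}G_{c,i}(-t)^i.$$
Let $\Lambda_W$ consist of all $Q\in U(\mathbf j,W)[t]$ such that, for every $c$,
$$Q\equiv\widetilde G_c\,Q_c\pmod{t^\mu}\qquad\text{for some }Q_c\in U(\mathbf j-\mathbf e_c,W+\mu)[t].\tag{7}$$
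This is a submodule that contains $t^\mu U(\mathbf j,W)[t]$.

Multiplication by $\widetilde G_c$ modulo $t^\mu$ is an injective map
$$\bigoplus_{i<\mu}t^i\,U(\mathbf j-\mathbf e_c,W+i)\longrightarrow\bigoplus_{i<\mu}t^i\,U(\mathbf j,W+i),$$
and its target contains $\bigoplus_{i<\mu}t^i\,U(\mathbf j,W)$. Hence
$$\operatorname{codim}\Lambda_W\le\sum_c\sum_{i<\mu}\big(h(\mathbf j,W+i)-h(\mathbf j-\mathbf e_c,W+i)\big).$$

Now choose $W$ with probability proportional to $z^Wh(\mathbf j,W)$. By (5), its mean is at most $32Nu^2+z/(1-z)\le33Nu^2$. Also,
$$\mathbb E\,\frac{\operatorname{codim}\Lambda_W}{h(\mathbf j,W)}\le\mu z^{-\mu}\rho(\mathbf j)\le8MBe^{-\gamma}.$$
By Markov's inequality, we can fix $W\le99Nu^2$ for which this ratio is at most $24MBe^{-\gamma}\le\eta B/2$.

By (6), the charge $\mathbf j$ is bounded. So $h(\mathbf j,W)$ and $\mu$ are at most a constant $C$ that depends only on $r,M,\eta$. Thus $\Lambda_W$ is a local condition of size $C$.

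The $\mathbb K$-linear map $U(\mathbf j,W)\otimes_{\mathbb F_q}\mathbb K\to\Omega[G^\pm]$ sends no nonzero constant vector to zero. Since $A$ is $C$-generic, some $Q\in\Lambda_W(A)$ of degree at most $(1+\eta B/2)n\le\eta Bn$ has a nonzero image $\widehat Q$.

**Step 5: Removing the hidden factors.** Among the Laurent monomials in the $G$-variables that occur in $\widehat Q$, choose one of largest weight. Let $\omega\in\Omega$ be its coefficient. Then $\omega\ne0$, and (a) holds.

Fix $c$ and $\alpha$, and specialize $t$ to $X-\alpha$. Let $\tau$ be the $\Omega$-algebra automorphism of $\Omega[G^\pm]$ that replaces $G_c(T)$ by $(T+t)G_c(T)$. Thus $\tau(G_{c,i})=tG_{c,i}+G_{c,i-1}$, with $G_{c,-1}=0$. It has three properties.

- It sends each Laurent monomial of $\widehat Q$ to $t^{j_c}$ times itself, plus terms of smaller weight.
- It sends $\widetilde G_c(t)$ to $-(-t)^\mu G_{c,\mu-1}$, since the sum telescopes.
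- It sends the image of any monomial of weight at most $d$ to an element with all coefficients in $\mathcal M_{c,\alpha}$. This is because it turns $\varphi(F)/G_c$ into $\big(\varphi(F)/(T+t)\big)/G_c$.

Apply $\tau$ to (7), and note that all weights involved are at most $W+2\mu\le d$. The last two properties show that every coefficient of $\tau(\widehat Q)$ lies in $t^\mu\mathcal M_{c,\alpha}$. By the first property, one of these coefficients is $t^{j_c}\omega$. This proves (b). ∎

## 5 List decoding of RS and RM codes

Throughout this section, $A$ is $C$-generic for a sufficiently large constant $C$, and both $n$ and $q/n$ are sufficiently large. We begin with the list size bound, which is the simplest use of Proposition 4.1.

### 5.1 The list size

A sequence $I_1,\dots,I_n$ of subsets of $[r+1]$ is **$\kappa$-weakly partition connected** if every partition $\mathcal P$ of $[r+1]$ satisfies
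$$\sum_{i}\big(\#\{\text{parts of }\mathcal P\text{ meeting }I_i\}-1\big)_+\ge\kappa(|\mathcal P|-1).$$
Let $E_I$ be the span of the forms $y_j-y_{j'}$ with $j,j'\in I$, where $y_{r+1}=0$.

The next statement is the full-rank theorem for reduced intersection matrices from [AGL24], which builds on [BGM23]. We use it only in this subsection.

**Theorem 5.1** ([AGL24]). *Let $r\ge1$, let $I_1,\dots,I_n$ be $\kappa$-weakly partition connected, and let $\beta_1,\dots,\beta_n$ be indeterminates. There is no nonzero $v\in\mathbb F_q(\beta_1,\dots,\beta_n)[x]^r$ of degree less than $\kappa$ such that $E_{I_i}$ annihilates $v(\beta_i)$ for every $i$.*

So the lattice defined by these vanishing conditions has a reduced basis with all degrees at least $\kappa$. The dual basis has degrees at most $-\kappa$. Its finite poles are simple and lie among the $\beta_i$, with residues in $E_{I_i}$. Hence $E_{I_1},\dots,E_{I_n}$ is $\kappa$-spanning.

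**Proposition 5.2.** *The code $\mathrm{RS}(A;k)$ is $\big(\frac L{L+1}(1-R-\epsilon),L\big)$-list decodable.*

*Proof.* Suppose distinct messages $f_1,\dots,f_{L+1}$ lie within this radius of a word $w$. Put $I_\alpha=\{i:f_i(\alpha)=w(\alpha)\}$ and $\kappa=\lfloor k+\epsilon n\rfloor$. Then $J=[L+1]$ satisfies
$$\sum_{\alpha\in A}(|I_\alpha\cap J|-1)_+\ge\kappa(|J|-1).$$
Take a minimal $J$ of size at least two with this property, and relabel it as $[r+1]$. The reverse inequality holds for every nonempty proper subset of $J$. Subtracting these inequalities over the parts of a partition shows that $(I_\alpha\cap J)_\alpha$ is $\kappa$-weakly partition connected.

Apply Proposition 4.1 to all the spaces $E_I$, with $\eta=\epsilon/3$, $\Omega=\mathbb K$, and $F_i(T)=(f_i-f_{r+1})(X+T)$. By (a), $\omega$ is a nonzero polynomial of degree at most $(k+\eta n)B$.

For $I=I_\alpha\cap J$, we have $\mathcal M_{I,\alpha}\subseteq\mathbb F_q[X]$. So (b) and (c) show that $\omega$ has at least $(\kappa-\eta n)B$ zeros, counted with multiplicity. This is impossible for $n>3/\epsilon$. ∎

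### 5.2 List recovery of RS codes

Identify each received word $w_b$ with its interpolating polynomial of degree less than $n$. Call $f$ **close** if it satisfies the condition of Theorem 1.1(a).

Fix an integer $K>(\ell+2)/\epsilon$. A **pattern** is a map $\chi:[K]\to\{0,1,\dots,\ell\}$. Let $|\chi|$ be the number of $i$ with $\chi(i)\neq0$. Let $E_\chi$ be the span of the forms $y_i-y_{i'}$ with $\chi(i)=\chi(i')\ne0$, where $y_K=0$. Take $B,d$ from Proposition 4.1 with $r=K-1$, $M=(\ell+1)^K$, and $\eta=1/K$. Put $s=(K-1)!\,B$.

Let $Y(T)=\sum_{j\le d}Y_jT^j$. Define coordinate systems $Y^{[0]}=Y$ and $Y^{[1]},\dots,Y^{[\ell]}$ by
$$Y(T)\equiv w_b(X+T)+Z_A(X+T)\,Y^{[b]}(T)\pmod{T^{d+1}}.\tag{8}$$
These are invertible affine changes of coordinates over $\mathbb K$. We identify $f$ with the point of $\mathbb K^{d+1}$ given by $Y(T)\equiv f(X+T)$.

The following is the interpolation step of the decoder.

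**Proposition 5.3.** *Let $\mathfrak p\subseteq\mathbb K[Y_0,\dots,Y_d]$ be absolutely prime, and suppose it contains no $Y_0-g$ with $g\in\mathbb K$. Then there is a polynomial $Q\notin\mathfrak p$, of degree at most $Ks$, that vanishes at every close $f$ in the zero set of $\mathfrak p$. If $\mathfrak p$ is given as in Lemma 2.3, then $Q$ can be computed in time $\widetilde O(n)$, with coefficients of degree $O(n)$.*

*Proof.* Let $\mathcal R=\mathbb K[Y]/\mathfrak p$, and let $V\subseteq\mathcal R$ be the image of the polynomials of degree at most $Ks$. Inside $V$, define the following modules.

- For $0\le b\le\ell$, let $\Gamma_b$ be the $\mathbb F_q[X]$-span of the monomials of degree at most $Ks$ in $Y^{[b]}$.
- Let $\Gamma_\infty$ be the $\mathcal O_\infty$-span of the monomials of degree at most $Ks$ in the $X^{-k}Y_j$.

Compute a reduced basis, with respect to $\Gamma_\infty$, of the lattice
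$$\Gamma=\Gamma_0\cap Z_A^s\Gamma_1\cap\dots\cap Z_A^s\Gamma_\ell.$$
Let $Q$ represent its first vector, which has degree $d_1$. By Section 2.1, this takes time $\widetilde O(n)$. We claim that
$$d_1<s(k+\epsilon n).\tag{9}$$

Assume (9), and evaluate $Q$ at a close $f$ in the zero set of $\mathfrak p$. Membership in $\Gamma_0$ shows that the value is a polynomial. Membership in $X^{d_1}\Gamma_\infty$ shows that its degree is at most $d_1$. If $f(\alpha)=w_b(\alpha)$, then the coordinates $Y^{[b]}$ of $f$ are regular at $\alpha$, so the value vanishes there to order at least $s$. By (9), the value is zero.

It remains to prove (9). The ring $\mathcal R^{\otimes K}$ is a domain. Let $\Omega$ be its fraction field, and let $Y^{(i)}(T)$ be the copy of $Y(T)$ in the $i$-th factor. Put $F_i=Y^{(i)}-Y^{(K)}$. Since the image of $Y_0$ in $\mathcal R$ is not in $\mathbb K$, we have $F(0)\ne0$. Proposition 4.1 gives a nonzero $\omega\in\mathcal R^{\otimes K}$ and integers $g_\chi$.

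We first show that every pattern satisfies
$$\sum_{\pi\in\mathrm{Sym}(K)}g_{\chi\circ\pi}\ge s(|\chi|-\ell-1).\tag{10}$$
Identify $[K]$ with $\mathbb Z/K\mathbb Z$. We may permute $\chi$ so that each nonzero value is taken on an interval. Then at least $\kappa=(|\chi|-\ell)_+$ indices $i$ satisfy $\chi(i)=\chi(i+1)\ne0$.

Fix $\pi$, and consider the $K$ patterns $\chi_j(i)=\chi(\pi(i)+j)$. The forms $y_{\pi^{-1}(i)}-y_{\pi^{-1}(i+1)}$, for $1\le i<K$, form a basis. Each lies in at least $\kappa$ of the spaces $E_{\chi_j}$. Choose distinct points $\beta_j$, and divide each form by the product of $x-\beta_j$ over those $j$. This shows that $(E_{\chi_j})_j$ is $\kappa$-spanning. By (c), we get $\sum_jg_{\chi_j}\ge(\kappa-1)B$. Summing over $\pi$ gives (10).

Let $\mathrm{Sym}(K)$ act by permuting the tensor factors, and define
$$\omega^*=Z_A^{s(\ell+1)}\prod_{\pi\in\mathrm{Sym}(K)}\pi(\omega).$$
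This is a nonzero element of $V^{\otimes K}$, since $K!\,B=Ks$.

Fix a pattern $\chi$, and use the coordinates $Y^{[\chi(i)]}$ in the $i$-th factor. If $\chi(i)=\chi(i')\ne0$, then (8) shows that, modulo $T^{d+1}$, the series $Y^{(i)}-Y^{(i')}$ is $Z_A(X+T)$ times a difference of coordinate series. Also, $X+T-\alpha$ divides $Z_A(X+T)$. So every element of $\mathcal M_{\chi,\alpha}$ is a polynomial of degree at most $B$ in these coordinates, with coefficients in $\mathbb F_q[X]$.

Apply (b) to each factor $\pi(\omega)$, at each $\alpha\in A$, and use (10). We obtain
$$\omega^*\in Z_A^{s|\chi|}\ \Gamma_{\chi(1)}\otimes\dots\otimes\Gamma_{\chi(K)}.$$
Tensoring with a free module commutes with finite intersections. So the intersection of these lattices over all $\chi$ equals $\Gamma^{\otimes K}$, and $\omega^*\in\Gamma^{\otimes K}$.

On the other hand, (a) shows that $\omega^*$ has degree at most $Ksk+s(\ell+2)n$ with respect to $\Gamma_\infty^{\otimes K}$. Tensor products of reduced basis vectors of $\Gamma$ form a reduced basis of $\Gamma^{\otimes K}$. Hence every nonzero element of $\Gamma^{\otimes K}$ has degree at least $Kd_1$. It follows that
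$$d_1\le s\Big(k+\frac{\ell+2}{K}\,n\Big),$$
which proves (9). ∎

*Proof of Theorem 1.1.* Proposition 3.1 provides the set $A$, and Proposition 5.2 gives (b). For (a), run the following recursive procedure, starting from $\mathfrak p=(0)$.

1. If $Y_0-g\in\mathfrak p$ for some $g\in\mathbb K$, output $g$ if it is a close polynomial, and return.
2. Otherwise, compute $Q$ by Proposition 5.3. Apply Lemma 2.3 to $\mathfrak p+(Q)$, and recurse on each ideal obtained.

A close $f$ in the zero set of $\mathfrak p$ is either output or lies in the zero set of one of the new ideals. The dimension drops in each recursive call, so the depth is at most $d+1$. Thus every close $f$ is output.

There are $O(1)$ calls. Every ideal encountered has $O(1)$ generators of degree $O(1)$, with coefficients of degree $O(n)$. Computing modulo such an ideal in bounded degree is linear algebra of size $O(1)$ over $\mathbb K$ [DS84]. So the total time is $\widetilde O(n)$, and the output has size $O_{\epsilon,\ell}(1)$. ∎

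### 5.3 List decoding of RM codes

We recover the coefficients in the last variable from the top down, as Kim and Kopparty [KK17] do, but in $O(1)$ large groups. Each group is handled by an interleaving argument in the style of [GGR11].

*Proof of Theorem 1.2.* We prove the list recovery version by induction on $m$, for all constants $\epsilon$ and $\ell$. Only finitely many instances of Theorem 1.1(a) are used, so one constant $C$ suffices. The case $m=1$ is Theorem 1.1(a). Put $\delta=\epsilon/4$.

*Tuples of polynomials.* We first extend the statement in $m-1$ variables to $h$-tuples of polynomials of degree less than $k'$. The input consists of $\ell'$ words with values in $\mathbb F_q^h$, and the required agreement fraction is $k'/n+\delta$.

Recover each of the $h$ components separately, and assemble the tuples in a tree, one component at a time. A pair $(x,b)$ is *live* for a partial tuple if the tuple agrees with the $b$-th word at $x$. Discard a partial tuple when its live pairs cover less than a $k'/n+\delta$ fraction of the points.

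The new components of two siblings agree on at most a $k'/n$ fraction of the points, by the Schwartz–Zippel lemma. So each sibling lacks at least $\delta n^{m-1}$ live pairs of the other, and these pairs were live for the parent. A path therefore branches at most $\ell'/\delta$ times. Each level has $O(1)$ nodes, and the total time is $\widetilde O(hn^{m-1})$.

*The induction step.* Write a close polynomial as $f=\sum_jf_j(X_1,\dots,X_{m-1})X_m^j$, so that $\deg f_j<k-j$. Put $h=\lceil\delta n\rceil\le2\delta n$. Suppose the $f_j$ with $j\ge k-ih$ are known, where $k-ih>0$. Subtract their contribution from $f$ and from the received words.

For each $x\in A^{m-1}$, apply Theorem 1.1(a) on the line $\{x\}\times A$, with degree bound $k-ih$ and slack $\delta$. Let $\zeta$ be the fraction of lines whose list contains the correct restriction. Counting agreements line by line gives
$$\frac kn+\epsilon\le\zeta+\frac{k-ih}n+\delta,\qquad\text{so}\qquad\zeta\ge\frac{(i+1)h}n+\delta.$$
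The next $h$ coefficients $f_j$ have degree less than $(i+1)h$. The decoder for tuples therefore finds a list of size $O(1)$ that contains them.

We branch over this list and continue. After at most $\lceil1/\delta\rceil$ stages, we have $O(1)$ candidates, among which are all close polynomials. We keep the close ones. The total time is $\widetilde O(n^m)$. ∎
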